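\documentclass[oneside,a4paper,12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}

\begin{document}

\title{Rank, Spheres and the Jordan Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
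We show that the diffeomorphism group of a simply connected compact Lie group is Jordan if and only if the rank is at most two, and we obtain the corresponding result for products of odd-dimensional spheres. In particular, Ghys's conjecture fails for simply connected manifolds, for example for $S^3\times S^3\times S^3$.
\end{abstract}

\maketitle

\section{Introduction}

\'Etienne Ghys conjectured that the diffeomorphism group of a compact manifold is Jordan, meaning that its finite subgroups have abelian subgroups of uniformly bounded index (see \cite[\S1]{CPS}). Csik\'os, Pyber and Szab\'o showed that this is false for $T^2\times S^2$ \cite{CPS}, and Mundet i Riera posed the problem of determining the manifolds for which it is true \cite{M19}. The compact counterexamples that we know of in the literature \cite{CPS,M17,Sz} all fibre over a torus. In this paper we construct simply connected ones, and we solve Mundet i Riera's problem for several classical families.

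\begin{theorem}
\label{th:main}
Let $M$ be a simply connected compact Lie group of rank $r$, a product of $r$ spheres of odd dimensions at least $3$, or the Stiefel manifold of $r$-frames in $\mathbb C^n$ or $\mathbb H^n$ with $r<n$. Then $\Diff(M)$ is Jordan if and only if $r\leq 2$.
\end{theorem}

Thus no degree of connectivity is enough to imply the Jordan property. In contrast, the symplectomorphism group of a closed simply connected symplectic manifold is always Jordan \cite{M18}.

The groups responsible for the failure are
\[ G_N=\langle a,b,z \mid a^N=b^N=z^p=1,\ [a,b]=z,\ z \text{ central}\rangle , \]
where $N$ is a power of an odd prime $p$. An abelian subgroup of $G_N$ has index at least $p$.

\begin{theorem}
\label{th:free}
Let $M$ be a closed simply connected manifold that satisfies one of the following conditions.
\begin{enumerate}
\item $M=B\times S^{2k-1}$, where $k\geq2$, $\dim B$ is even and $T^2$ acts on $B$ with finite stabilisers.
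\item $\dim M$ is odd and $\SU(2)\times T^2$ acts on $M$ with finite stabilisers, with $\SU(2)$ acting freely.
\item $\dim M$ is even and $\SU(2)\times S^1\times T^2$ acts on $M$ with finite stabilisers, with $\SU(2)\times S^1$ acting freely.
\end{enumerate}
Then, for every sufficiently large prime $p$ and every sufficiently large power $N$ of $p$, the group $G_N$ acts freely and smoothly on $M$.
\end{theorem}

The simplest of these groups is the Heisenberg group $G_p$, which acts freely on $T^2\times S^3$ \cite[\S2]{CPS}. Its cohomology is an obstacle to acting on simply connected spheres of small dimension: a free action on $S^n\times S^n$ requires $n\geq 2p-1$ \cite{Lewis}. Our way round this resembles a step in Symonds' proof of Carlson's coclass conjecture \cite{Sy}. He obtains bounds independent of the order of a $p$-group by moving to an $\Omega$-extendible group, where the cohomology has parameters in degree $2$ (see also \cite{BP,Weigel}). The obstruction to the existence of the parameters is removed by comparing the group with a neighbour in a tower of $p$th powers \cite[3.3, 4.1]{Sy}.

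The group $G_N$ is $\Omega$-extendible as soon as $N\geq p^2$. By going further along this tower we remove all the obstructions to building a fibration with fibre a lens space of fixed dimension. Surgery then turns its total space into a quotient of $M$. The general scheme of constructing actions from fibrations and surgery is well established (see \cite{AS,CW,HU}); what matters here is that the manifold does not depend on $p$.

The other half of Theorem~\ref{th:main} is a case of a more general result.

\begin{theorem}
\label{th:jordan}
If $M$ is a closed connected orientable manifold such that $\dim H^*(M;\Q)\leq 4$, then $\Diff(M)$ is Jordan.
\end{theorem}

This covers every product of two spheres and every rational homology sphere. The Jordan property was known for integral homology spheres and for manifolds of non-zero Euler characteristic \cite{M19}; see \cite[\S2]{Msurvey} for the other known cases. The last step of the proof studies a fixed torus whose normal bundle has non-zero degree, as Mundet i Riera and S\'aez-Calvo do in dimension $4$ \cite{MS}. Theorem~\ref{th:jordan} depends on the classification of finite simple groups through \cite{CPS}, but Theorem~\ref{th:free} does not.

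Manifolds and actions are smooth throughout. We do not decide whether Theorem~\ref{th:jordan} holds for homeomorphisms, nor do we settle mixed products such as $S^3\times S^3\times S^2$.

\section{Lens Space Fibrations}
\label{se:fib}

Fix an odd prime $p$. The letter $N$ denotes a power of $p$ and $Q_N=(\Z/N)^2$. Let $P=S^2\cup_{p^e}D^3$ be a Moore space, $e\geq1$, and let $P_d$ be its $d$th Postnikov section, so $P_2=K(\Z/p^e,2)$. For $N\geq p^e$, let $x_1,x_2\in H^1(Q_N;\Z/p^e)$ be the two coordinates.

\begin{lemma}
\label{le:tower}
Given $d\geq 2$, the map $x_1x_2\colon BQ_N\to P_2$ lifts to $P_d$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
The ring $H^*(Q_N;\mathbb F_p)$ has two exterior generators of degree $1$ and two polynomial generators of degree $2$. Inflation to $Q_{pN}$ kills the latter, so it is zero in degrees above $2$. By induction on $|\pi|$, if $\pi$ is a finite abelian $p$-group and $i>2$, then every element of $H^i(Q_N;\pi)$ dies when $N$ is increased sufficiently. The obstruction to lifting from $P_{j-1}$ to $P_j$ lies in $H^{j+1}(Q_N;\pi_j(P))$, and $\pi_j(P)$ is a finite $p$-group. We remove these obstructions in turn for $j=3,\ldots,d$.
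\end{proof}

We treat cases (1) and (2) of Theorem~\ref{th:free} together. Let $H\leq \mathrm U(k)$ be either the trivial group, with $k\geq2$, or $\SU(2)$, with $k=2$. Let $R$ be a closed manifold on which $H\times T^2$ acts with finite stabilisers, such that $H$ acts freely and $B=R/H$ is simply connected. Set
\[ M=R\times_H S^{2k-1}. \]
This is $B\times S^{2k-1}$ in the first case and $R$ in the second. Assume that $p$ does not divide the order of any stabiliser, which excludes finitely many primes. Then $Q_N\leq T^2$ acts freely on $B$. Let $C$ be the subgroup of order $p$ in the group of scalars $S^1\leq \mathrm U(k)$ and put $L=S^{2k-1}/C$.

\begin{proposition}
\label{pr:fib}
For all sufficiently large $N$ there is a fibration $L\to E\to B/Q_N$ such that
\begin{enumerate}
\item the fundamental group of the base acts trivially on $H_*(L)$,
\item the pullback to $B$ is fibre homotopy equivalent to $M/C\to B$, and
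\item $\pi_1(E)\cong G_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Aut_0(L)$ be the identity component of the monoid of self-maps of $L$. Its classifying space $Y$ is simply connected and carries a universal fibration with fibre $L$ \cite{May}. The space $L$ is simple, so by Federer's spectral sequence \cite{Fe} the group $\pi_j(\Aut_0(L))$, $j\geq1$, is built from subquotients of the groups $H^i(L;\pi_{i+j}(L))$. These are finite unless $i=0$ and $j=2k-1$. Hence $\pi_j(Y)$ is finite for $j\neq 2k$.

The action of $H\times S^1/C$ on $L$ gives a map $\rho\colon BH\times B(S^1/C)\to Y$. Let $d=\dim B$ and let $W\subseteq BH$ be a point or $\mathbb HP^d$, as appropriate. The restriction of $\rho$ to $W\times\mathbb CP^1$ defines an element
\[ \gamma\in\pi_2(\Map(W,Y),\rho|_W). \]
An $i$-cell of $W$ contributes a subquotient of $\pi_{i+2}(Y)$ to this group. Since $W$ has no cell of dimension $2k-2$, the group is finite. Choose $m$ prime to $p$ and $e\geq1$ with $p^em\gamma=0$. Then $m\gamma$ extends over the Moore space $P$, and we obtain a map $\Phi\colon W\times P\to Y$ that agrees with $\rho$ on $W\times\{*\}$.

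Let $\tau\in H^2(Y;\Z/p)$ be the transgression of a generator of $H^1(L;\Z/p)$. It is non-zero on $B(S^1/C)$, because the total space of the fibration there is homotopy equivalent to $\mathbb CP^{k-1}$, which is simply connected. So $\tau$ is non-zero on $\mathbb CP^1$, and $\Phi^*\tau$ generates $H^2(W\times P;\Z/p)=H^2(P;\Z/p)$.

Take $N$ as in Lemma~\ref{le:tower} and write $Q=Q_N$. For a complex of dimension at most $d$, homotopy classes of maps to $P$ and to $P_d$ are the same. Hence the composite $B/Q\to BQ\to P_d$ lifts to a map $u\colon B/Q\to P$, and $u$ becomes null-homotopic on $B$. Let $c\colon B/Q\to W$ classify the principal $H$-bundle $R/Q\to B/Q$. We define $E$ by the map $\Phi\circ(c,u)\colon B/Q\to Y$.

Property (1) holds because $Y$ is simply connected. On $B$ the classifying map is homotopic to that of $R\times_HL=M/C$, which gives (2). As $M$ is simply connected, (2) shows that $\pi_1(E)$ is an extension of $Q$ by $\pi_1(L)=C$, necessarily central. By naturality of the transgression, its extension class pulls back to the image of $\tau$ in $H^2(B/Q;\Z/p)$, up to a unit. The map $H^2(Q;\Z/p)\to H^2(B/Q;\Z/p)$ is injective, since $B$ is simply connected. The extension class is therefore a non-zero multiple of $x_1x_2$ modulo $p$, and (3) follows.
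\end{proof}

\section{Surgery}
\label{se:surg}

We use standard surgery theory \cite{Br,Wall}, together with Bak's theorem that $L^h_D(\Z G)=0$ when $D$ and $|G|$ are both odd \cite{Bak}.

\begin{proposition}
\label{pr:surg}
In the setting of Proposition~\ref{pr:fib}, suppose that $D=\dim M$ is odd, that $p>D+2$ and that $p$ does not divide the order of the group of homotopy spheres $bP_{D+1}$. Then $E$ is homotopy equivalent to a closed manifold $E'$ whose universal cover is diffeomorphic to $M$. The composite $M\to E'\to B/Q_N$ is homotopic to the projection.
\end{proposition}

\begin{proof}
Note that $D\geq5$. The base and fibre of $E$ are closed manifolds. So $E$ has the homotopy type of a finite complex, by induction over the cells of the base, and it is a Poincar\'e complex of dimension $D$ \cite{Go}. It is orientable because its fundamental group has odd order.

Proposition~\ref{pr:fib}(2) gives a homotopy equivalence $h\colon M\to\widetilde E$ over $B$. Let $\pi\colon M\to E$ be its composite with the covering map. Both $S^{2k-1}\to L$ and $B\to B/Q_N$ are $\Z[1/p]$-homology equivalences, since in each case the covering group is a $p$-group acting trivially on homology. By the Serre spectral sequence, so is $\pi$. Regarding $\pi$ as an inclusion, we have $H^*(E,M;A)=0$ for every finite abelian group $A$ of order prime to $p$.

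Let $\xi$ be a stable inverse of the pullback to $E$ of the vector bundle $T(B/Q_N)\oplus (R/Q_N\times_H\mathbb C^k)$. Then $\pi^*\xi$ is the stable normal bundle of $M$. If $\nu$ is the Spivak fibration of $E$ then $\pi^*\nu$ is a Spivak fibration of $M$. By uniqueness, there is a stable fibre homotopy equivalence $\phi$ from the sphere bundle of $\pi^*\xi$ to $\pi^*\nu$ that carries the collapse map of $M$ to the transfer of the collapse map of $E$.

The obstructions to extending $\phi$ over $E$ lie in $H^i(E,M;\pi_i(BF))$ for $i\leq D+1$, where $BF$ classifies stable spherical fibrations. The group $\pi_i(BF)$ is finite and has no $p$-torsion for $i<2p-2$, so $\phi$ extends. The extension determines a degree one normal map $E'\to E$ whose lift to $\widetilde E$ is normally bordant to $h$. By Bak's theorem we can take $E'\to E$ to be a homotopy equivalence.

Now $\widetilde{E'}\to\widetilde E$ and $h$ are normally bordant homotopy equivalences to a simply connected complex. Hence $\widetilde{E'}$ is diffeomorphic to $M\#\Sigma$ for some $\Sigma\in bP_{D+1}$, compatibly up to homotopy with the maps to $\widetilde E$. Choose $\Sigma'\in bP_{D+1}$ with $|G_N|\Sigma'=-\Sigma$ and replace $E'$ by $E'\#\Sigma'$.
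\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
In cases (1) and (2) take the deck transformations in Proposition~\ref{pr:surg}. In case (3), apply that proposition to $M/S^1$, with $B=M/(\SU(2)\times S^1)$. The circle bundle $M/\SU(2)\to B$ descends to $B/Q_N$; pull it back to $E'$. Its further pullback to $\widetilde{E'}\cong M/S^1$ carries a free action of $G_N$ and is isomorphic to $M\to M/S^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:jordan}]
In every case $H^*(M;\Q)$ is an exterior algebra on $r$ generators of odd degree. So Theorem~\ref{th:jordan} applies when $r\leq2$, and $\dim M\equiv r \pmod 2$.

Suppose that $r\geq3$. For a product of spheres, apply Theorem~\ref{th:free}(1) to the first three factors and act trivially on the rest. In the other cases a compact group of rank $r$ acts freely on $M$, namely $M$ itself, $\mathrm U(r)$ or $\mathrm{Sp}(r)$. A simple root gives a subgroup $\SU(2)$, which commutes with a torus of rank $r-1$ meeting it in at most two elements. If $r$ is odd we are in case (2). If $r$ is even then the torus has rank at least $3$ and contains a circle that meets $\SU(2)$ trivially, so we are in case (3). Since $p$ can be arbitrarily large, $\Diff(M)$ is not Jordan.
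\end{proof}

\section{Limits}
\label{se:lim}

The rest of the paper is devoted to Theorem~\ref{th:jordan}. We argue by contradiction with a sequence of $p$-groups. The prime may or may not tend to infinity, and passing to a limit lets us treat both cases at once.

Fix a non-principal ultrafilter on $\mathbb N$. From now on the prime $p$, the groups and the submanifolds depend on an index in $\mathbb N$, which we suppress. Statements about them are meant to hold on a set of indices in the ultrafilter. A positive integer is \emph{bounded} if it is constant on such a set, and \emph{large} otherwise. The same words apply to a finite group according to its order. An action is \emph{almost free} if the maximum order of a stabiliser is bounded.

\begin{proposition}
\label{pr:heis}
Let $M$ be a closed connected manifold such that $\Diff(M)$ is not Jordan. Then there are $p$-groups $G=\langle a,b\rangle\leq\Diff(M)$ such that $z=[a,b]$ is central and of large order, the number of different stabilisers $G_x$ is bounded, and every $G_x$ is normal.
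\end{proposition}

The proof is given in Section~\ref{se:misc}. These properties survive when $a$ and $b$ are replaced by $a^c$ and $b^c$ with $c$ bounded. We call this \emph{shrinking} $G$; it moves $G$ inside any given subgroup of bounded index.

For a sequence of $\Z_p$-modules $V$, let $V_\infty$ be their ultraproduct tensored with $\Q$. This is an exact functor that kills modules of bounded exponent. The ring $\cO=(\Z_p)_\infty$ is a valuation ring containing $\Q$. Write $\fm$ for its maximal ideal and $\kappa$ for its residue field, which has characteristic $0$. Every non-zero element of $\cO$ is a unit times a power $t$ of $p$, and $t\in\fm$ if and only if $t$ is large. If $A$ is a finite abelian $p$-group with a bounded number of generators, then $A_\infty\cong\bigoplus_{j=1}^{\rho}\cO/t_j$, where the $t_j$ are the large invariant factors of $A$. We call $\rho$ the rank of $A_\infty$.

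For a sequence of spaces $X$ and a quotient ring $\Lambda$ of $\cO$, set $C^*(X;\Lambda)=C^*(X;\Z_p)_\infty\otimes_\cO\Lambda$. Then
\[ H^*(X;\cO)=H^*(X;\Z_p)_\infty,\qquad H^*(X;\kappa)=\varinjlim_{t\text{ large}}H^*(X;\Z/t)_\infty . \]
Suppose that $X$ is a closed manifold with bounded dimension and bounded mod-$p$ Betti numbers, and set $\beta(X)=\dim_\kappa H^*(X;\kappa)$. This is $\dim H^*(X;\Q)$ plus twice the number of large cyclic summands in the torsion of $H^*(X;\Z_p)$. If $t$ is large and divides the orders of these summands, then $|H^*(X;\Z/t)|$ is $t^{\beta(X)}$ times a bounded factor.

\begin{definition}
Such an $X$ is \emph{admissible} if it is connected and orientable and $\beta(X)\leq4$.
\end{definition}

The constant sequence given by the manifold $M$ in Theorem~\ref{th:jordan} is admissible.

\begin{lemma}
\label{le:trivial}
If a finite group acts on an admissible $X$ and $t$ is a power of $p$, then a subgroup of bounded index acts trivially on $H^*(X;\Z_p)$ and on $H^*(X;\Z/t)$.
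\end{lemma}

This is also proved in Section~\ref{se:misc}.

\begin{lemma}
\label{le:smith}
Let a finite $p$-group $K$ act on an admissible $X$.
\begin{enumerate}
\item If the action is almost free then $H^i_K(X;\kappa)=0$ for $i>\dim X$.
\item If $K$ is large and cyclic and acts almost freely outside $X^K$, then $\beta(X^K)\leq\beta(X)$. Each component of $X^K$ is admissible and has even codimension.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'$ be empty in (1) and $X^K$ in (2). Filter by the skeleta of an equivariant triangulation. The stabiliser of a simplex outside $X'$ is bounded, so its cohomology in positive degrees has bounded exponent. Hence $H^i_K(X,X';\Z/t)$ has bounded exponent for $i>\dim X$. This proves (1).

In (2), the mod-$p$ Betti numbers of $X^K$ are bounded, by Smith theory. Take $t$ large, dividing $|K|$ and the orders of the large torsion summands for $X$ and $X^K$, and take $i=\dim X+1$. The restriction map
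\[ H^i_K(X;\Z/t)\to H^i_K(X^K;\Z/t)\cong H^*(X^K;\Z/t) \]
has bounded cokernel. As $K$ is cyclic, $|H^j(K;V)|\leq|V|$ for every finite module $V$, so the source has order at most $|H^*(X;\Z/t)|$. Thus $\beta(X^K)\leq\beta(X)$. Every character of $K$ that occurs in the normal bundle of $X^K$ has bounded kernel, hence order greater than $2$. The normal bundle therefore has a complex structure, and the last assertion follows.
\end{proof}

\section{Parameters}
\label{se:par}

Let $A$ be a finite abelian $p$-group with a bounded number of generators. Write $\hat A=H^2(A;\cO)$, which is the dual of $A_\infty$. If $A_\infty$ has rank $\rho$ then $\Sym(\hat A)\otimes\kappa=\kappa[y_1,\ldots,y_\rho]$. We indicate reduction modulo $\fm$ by a bar.

If $\rho=1$ then $H^*(A;\cO)=\Sym(\hat A)$. If $\rho=2$, with large invariant factors $t_2\mid t_1$, then the Gysin sequence of $B(\Z/t_1\times\Z/t_2)\to B\Z/t_1\times\mathbb CP^\infty$ gives
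\begin{equation}
\label{eq:coh}
H^{\mathrm{even}}(A;\cO)=\Sym(\hat A),\qquad H^{\mathrm{odd}}(A;\cO)\cong(\cO/t_2)[y_1,y_2],
\end{equation}
the latter as a module, with a shift in degree. We will use several times the fact that a polynomial $e$ with $\bar e\neq0$ is not a zero divisor in $(\cO/t)[y_1,y_2]$, because one of its coefficients is a unit.

\begin{lemma}
\label{le:par}
Suppose that $\rho\geq1$ and that $A$ acts almost freely on an admissible $X$ and trivially on $H^*(X;\Z_p)$.
\begin{enumerate}
\item We have $\rho\leq2$. If $\rho=2$ then $H^*(X;\cO)$ is an exterior algebra on two classes $v_1,v_2$ of odd degrees $2k-1\leq2l-1$.
\item Whenever $H^*(X;\cO)$ has this form, the classes $v_1,v_2$ transgress in the Borel spectral sequence to elements $e_1\in\Sym^k(\hat A)$ and $e_2\in\Sym^l(\hat A)$. The polynomials $\bar e_1,\bar e_2$ have no common non-trivial zero over the algebraic closure of $\kappa$.
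\item Suppose that the action extends to a group containing $A$ as a normal subgroup and acting trivially on $H^*(X;\Z_p)$. If $\sigma$ is the automorphism of $\Sym(\hat A)$ induced by an element of this group, then
\[ \sigma e_1=e_1,\qquad \sigma e_2-e_2=fe_1 \]
for some $f\in\Sym^{l-k}(\hat A)$, with $f=0$ if $k=l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a version of the minimal Hirsch--Brown model (cf.\ \cite{AP}). Cochain algebras are algebras over the Barratt--Eccles operad \cite{BF}, and this structure passes to $\mathcal C=C^*(BA;\kappa)$. Since $\kappa$ has characteristic $0$, the algebra $\mathcal C$ is quasi-isomorphic to a commutative one \cite[Part II]{KM}. Its cohomology $\Lambda[x_1,\ldots,x_\rho]\otimes\kappa[y_1,\ldots,y_\rho]$ is free graded-commutative, so $\mathcal C$ is quasi-isomorphic to its cohomology.

Choose a large $t$ dividing the orders of the large torsion summands for $X$. Passing to a subgroup of bounded index in $A$ does not change $H^*(A;\cO)$, so by Lemma~\ref{le:trivial} we can assume that $A$ acts trivially on $H^*(X;\Z/t)$. This group is the sum of a free $\Z/t$-module and a bounded group. Filter $C^*(X;\Z/t)$ by its canonical truncations, take cochains of $A$, pass to the limit and extend scalars to $\kappa$. We find that the $\mathcal C$-module $C^*(EA\times_AX;\kappa)$ is built by attaching free modules, one generator for each element of a basis of $H^*(X;\kappa)$. Each generator is attached only to generators of strictly lower degree.

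Now set the $x_i$ equal to $0$. We obtain a free differential graded module over $\kappa[y_1,\ldots,y_\rho]$ of rank $\beta(X)$. Its differential $\delta$ is a triangular matrix of homogeneous polynomials with no constant term. By Lemma~\ref{le:smith}(1), the module becomes acyclic, and so contractible, when any $y_i$ is inverted. Therefore $\delta$ has rank $\beta(X)/2$ at every non-zero point over the algebraic closure of $\kappa$.

If $\beta(X)=2$ then a single polynomial has no non-trivial zero, so $\rho=1$. If $\beta(X)=4$, take a basis $h_0,\ldots,h_3$ in order of degree and write
\[ \delta h_1=\epsilon_1h_0,\quad \delta h_2=\epsilon_2h_0+\varphi h_1,\quad \delta h_3=\gamma_0h_0+\gamma_1h_1+\gamma_2h_2. \]
Suppose that $\epsilon_1=0$. Then $\delta h_2\neq0$, so $\delta^2h_3=0$ forces $\gamma_2=0$. The polynomial $\epsilon_2\gamma_1-\varphi\gamma_0$ then has no non-trivial zero, and again $\rho=1$.

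So if $\rho\geq2$ then $\epsilon_1\neq0$, and $\delta^2h_2=0$ gives $\varphi=0$. When $\varphi=0$, the rank of $\delta$ at a common zero of $\epsilon_1,\epsilon_2$ is at most $1$, so there is no non-trivial common zero. It follows that $\rho=2$ and that both $\epsilon_i$ are non-zero. Hence $h_1$ and $h_2$ have odd degree. A large torsion summand would make their degrees adjacent, so $H^*(X;\cO)$ is free. Poincar\'e duality completes the proof of (1).

For (2), the class $v_1$ transgresses for reasons of degree, and $\bar e_1=\epsilon_1$ if we take $h_i=\bar v_i$. The only obstruction to transgressing $v_2$ is a differential $v_2\mapsto\theta v_1$ with $\theta$ of odd degree. Whether it comes before or after the transgression of $v_1$, it forces $\theta e_1=0$. For $\rho=1$ there is no odd cohomology, and for $\rho=2$ we get $\theta=0$ from \eqref{eq:coh} and $\bar e_1\neq0$. So $v_2$ transgresses to some $e_2$, and $\bar e_2\equiv\epsilon_2$ modulo $\epsilon_1$ by naturality. Also $\varphi=0$, by parity, so $\bar e_1,\bar e_2$ have no common non-trivial zero.

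Part (3) is naturality of the transgression, since $e_2$ is well defined if $k=l$ and is defined modulo $e_1$ otherwise.
\end{proof}

We can now show that two parameters leave no room for a large commutator.

\begin{proposition}
\label{pr:almostfree}
Let $G=\langle a,b\rangle$ be a finite $p$-group in which $z=[a,b]$ is central. If $G$ acts almost freely on an admissible $X$, then the order of $z$ is bounded.
\end{proposition}

\begin{proof}
Suppose that the order $n$ of $z$ is large. After shrinking $G$ we can assume that it acts trivially on $H^*(X;\Z_p)$.

We first linearise by Baer's method. On $G_0=\langle a^2,b^2,z\rangle$ the formula
\[ \omega(a^{2i}b^{2j}z^h,\,a^{2i'}b^{2j'}z^{h'})=z^{2(ij'-i'j)} \]
defines an alternating bimultiplicative square root of the commutator. The operation $x+y=xy\,\omega(x,y)^{-1}$ makes $G_0$ into an abelian group, with the commutator as a Lie bracket. Its limit $\fg$ is a Lie algebra over $\cO$ of rank at most $3$, and $[\fg,\fg]=\cO z\cong\cO/n$ is central. Write $\fg[t]$ for the submodule killed by $t$.

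Let $\fa\subseteq\fg$ be a finitely generated abelian subalgebra and suppose that $[x,\fa]\subseteq\fa$. Multiply $x$ and the generators of $\fa$ by constant integers to clear denominators and bounded torsion. We obtain an abelian subgroup $A$ with $A_\infty=\fa$, normalised by an element that acts on $\fa$ as $1+c\ad x$, with $c\in\Q^\times$. So Lemma~\ref{le:par} applies to $\fa$ and $x$. The unit $c$ will make no difference, and we omit it.

A submodule of rank at least $2$ that contains $z$ also contains some $x\neq0$ with $\cO x\cap\cO z=0$, hence an abelian subalgebra of rank $2$. This applies to $\fg$, so $H^*(X;\cO)$ is as in Lemma~\ref{le:par}(1).

\smallskip
\emph{Step 1: $k\geq2$.} Suppose that $k=1$ and take $v_1$ in $H^1(X;\Z_p)$. Its transgression for $G$ is a character of $G$. The kernel gives an ideal $\fk$ of $\fg$ containing $z$, with $\fg/\fk$ cyclic. On every abelian subalgebra of $\fk$ we have $e_1=0$, so none has rank $2$. Thus $\fk$ is cyclic, say $\fk\cong\cO/t$.

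A generator of $\fg/\fk$ acts on $\fk$ by $1+s$, where $s\neq0$ and $s^2=0$ in $\cO/t$. For $\fk$ the class $e_2=c_2y^l$ is invariant, so $lsc_2=0$ and $c_2\in\fm$. Then $\bar e_1=\bar e_2=0$, contrary to Lemma~\ref{le:par}(2).

\smallskip
\emph{Step 2: there is no submodule $\fa\cong(\cO/t)^2$ with a basis $w,w'$ such that $w$ is central and $[x,w']=sw\neq0$ for some $x\in\fg$ and $s\in\cO$.} Otherwise, with a suitable sign in the dual basis, $\sigma y=y+sy'$ and $\sigma y'=y'$. For a polynomial $e$, Taylor's formula gives $\sigma e-e=s\Delta e$, where
\[ \Delta e=\sum_{j\geq1}\frac{s^{j-1}(y')^j}{j!}\,\frac{\partial^je}{\partial y^j}. \]
From $s\Delta e_1=0$ we get $\Delta\bar e_1=0$. Looking at the highest power of $y$ in $\bar e_1$, we see that $\bar e_1$ is a multiple of $(y')^k$. By Lemma~\ref{le:par}(2) it is non-zero, and $y^l$ occurs in $\bar e_2$.

Now $s\Delta e_2=fe_1$ and $e_1$ is not a zero divisor modulo $s$, so $f=sf'$ for some $f'$. Hence $\Delta\bar e_2=\bar f'\bar e_1$. The monomial $y^{l-1}y'$ occurs on the left, so $k=1$, contrary to Step 1.

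\smallskip
\emph{Step 3: $\fg$ has rank $2$.} Suppose that the rank is $3$. Take a large $t$ dividing $n$ and all the invariant factors of $\fg$. Then $\fg[t]\cong(\cO/t)^3$ has a basis $w,w',x$ with $w=(n/t)z$. It is not abelian, by Lemma~\ref{le:par}(1), so $[x,w']$ is a non-zero element of $\cO z\cap\fg[t]=\cO w$. This contradicts Step 2.

\smallskip
\emph{Step 4: the contradiction.} Write $\fg=\cO x_1\oplus\cO x_2\cong\cO/t_1\oplus\cO/t$ with $t\mid t_1$. Since $[x_1,x_2]$ generates $\cO z$, we have $n\mid t$. Write $z=sx$ with $x\notin\fm\fg$, and choose $x'$ so that $\fg=\cO x+\cO x'$ and $[x',x]=sx$. The annihilator of $x$ is generated by $sn$, and $t\mid sn$ because $x\notin\fm\fg$. As $z$ is central, $s^2x=0$, so $n\mid s$. Note that $n\fg$ is central.

Suppose that $t\mid s$. The element $w=(sn/t)x$ is central and has annihilator $(t)$, so it belongs to a basis $w,w'$ of $\fg[t]\cong(\cO/t)^2$. This submodule contains $x_2$, so $[x_1,w']\neq0$. Also $[x_1,w']\in\cO z\subseteq\cO w$. This contradicts Step 2.

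Therefore $t\in s\fm$, and $u=t/n$ lies in $\fm$. The abelian ideal $\fa=\cO x+n\fg$ has rank $2$, and $\fa[u]=\fg[u]\cong(\cO/u)^2$ lies in $n\fg$. Let $\sigma$ be induced by $x'$. It acts trivially on $\Sym(\hat A)/u=(\cO/u)[y_1,y_2]$, so $fe_1\equiv0$ modulo $u$. Hence $u$ divides $f$.

Restrict to $\cO x$. Its cohomology is $\cO[y]/(sny)$, and $\sigma y=(1\pm s)y$ with $s^2y=0$. Let $e_1$ and $e_2$ restrict to $c_1y^k$ and $c_2y^l$. The equations in Lemma~\ref{le:par}(3) become
\[ ksc_1=0,\qquad lsc_2\in(uc_1)\qquad\text{in }\cO/sn. \]
The first gives $n\mid c_1$. Since $un=t$ and $t\mid sn$, the second then gives $t\mid sc_2$, so $c_2\in\fm$. Thus the surjection $\kappa[y_1,y_2]\to\kappa[y]$ kills both $\bar e_1$ and $\bar e_2$, contrary to Lemma~\ref{le:par}(2).
\end{proof}

\section{Fixed Points}
\label{se:fix}

Let $M$ be as in Theorem~\ref{th:jordan} and suppose that $\Diff(M)$ is not Jordan. Take $G$ from Proposition~\ref{pr:heis} and shrink it so that it acts trivially on $H^*(M;\Q)$.

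Let $X$ be an invariant submanifold, and let $K_0$ be a large cyclic subgroup of the image of $G$ in $\Diff(X)$ that has a fixed point. The stabilisers in $K_0$ form a chain of bounded length; let $K$ be the smallest large one. Then $X^K$ is non-empty and $K$ acts almost freely outside it. We call such a subgroup \emph{good}. The set $X^K$ is $G$-invariant, because the stabilisers in $G$ are normal.

\begin{lemma}
\label{le:descent}
Let $X$ be a $G$-invariant admissible submanifold of $M$. Then a large subgroup of $\langle z\rangle$ has a fixed point in $X$. Moreover, $\dim X$ is even and $H^*(X;\cO)$ is free of rank $4$, with two basis elements of odd degree.
\end{lemma}

\begin{proof}
If the image of $G$ in $\Diff(X)$ does not act almost freely, then some stabiliser contains a large cyclic subgroup, hence a good one, $K$. Replace $X$ by a component of $X^K$ and shrink $G$ so as to preserve it. By Lemma~\ref{le:smith}(2) the component is admissible, $\beta$ does not increase and the dimension drops by a positive even number. After a bounded number of steps we reach an admissible $X'\subseteq X$ on which $G/S$ acts almost freely, where $S$ is the kernel of the action. By Proposition~\ref{pr:almostfree}, a bounded power of $z$ lies in $S$. This proves the first assertion.

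Let $s\in S$, $g\in G$ and $x\in X'$. Since $X'$ is connected, all the conjugates $g^{-j}sg^j=s[s,g]^j$ have the same eigenvalues on $T_xM$. The elements $s$ and $[s,g]$ commute, so every eigenvalue of $[s,g]$ has order at most $\dim M$. As $S$ acts faithfully on $T_xM$, the order of $[s,g]$ is bounded.

It follows that $S$ has bounded image in $G/Z(G)\cong(\Z/n)^2$, where $n$ is the order of $z$. Now $G/S$ has an abelian subgroup $A$ of bounded index, and we have just shown that $A_\infty$ has rank at least $2$. By Lemmas~\ref{le:trivial} and~\ref{le:par}(1), $\beta(X')=4$ and $\dim X'$ is even. The same is therefore true of $X$.

By Poincar\'e duality, large torsion in the cohomology of $X$ would occur in two different degrees and force $\beta(X)\geq6$. So $H^*(X;\cO)$ is free, and it only remains to see that $\chi(X)=0$. The number $|\chi(X)|$ is at most $4$ and is divisible by the size of the smallest orbit. If it were non-zero, a subgroup of bounded index in $G$ would fix a point and so embed in $\mathrm O(\dim M)$. Jordan's theorem would then bound the order of $z$.
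\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:jordan}]
Applied to $M$, Lemma~\ref{le:descent} gives a good subgroup $K\leq\langle z\rangle$. Let $F=M^K$. Shrink $G$ so that it preserves the components of $F$ and acts trivially on their $\Z_p$-cohomology. Each component has $\beta=4$ by Lemma~\ref{le:descent}, while $\beta(F)\leq4$, so $F$ is connected. A subgroup of bounded index in $K$ is again good, with the same fixed set, so we can still assume that $K\leq[G,G]$.

Write the normal bundle of $F$ as a sum of non-zero complex bundles $\nu_1,\ldots,\nu_m$, where $m\geq1$ and $K$ acts on $\nu_j$ by a character $\chi_j$ of large order, with $\chi_i\neq\chi_j^{\pm1}$ for $i\neq j$. Since $K$ is central, these are $G$-bundles. Let $\Gamma$ be the group generated by the $\chi_j$ in the ultraproduct of the character groups of $K$. If its torsion subgroup has exponent $c$, replace $K$ by $K^c$ and regroup the summands. In this way we make $\Gamma$ free abelian.

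We claim that $c_1(\nu_j)\neq0$ in $H^2(F;\cO)$. The term $H^1(G;H^1(F;\Z_p))$ of the Borel spectral sequence vanishes, because the coefficients are torsion-free with trivial action. So if the claim were false, the equivariant first Chern class of $\nu_j$ would come from $H^2(G;\cO)$. Its restriction to $K$ at a point of $F$ would be zero, since $K\leq[G,G]$. But this restriction is a bounded positive power of $\chi_j$, which has large order. This proves the claim.

By Lemma~\ref{le:descent}, the only non-zero even cohomology of $F$ lies in degrees $0$ and $\dim F$. Hence $F$ is a $2$-torus, and every degree $d_j=\langle c_1(\nu_j),[F]\rangle$ is non-zero.

There is a bounded $c$ such that every $g\in K$ with $g^c\neq1$ satisfies $M^g=F$ and $\chi_j(g)\neq\pm1$ for all $j$. For such $g$, the $G$-signature theorem \cite[6.12]{AtS} says that $\Sign(g,M)$ is a non-zero constant times
\[ \Big\langle\prod_j\prod_x\frac{\chi_j(g)e^{2x}+1}{\chi_j(g)e^{2x}-1},\,[F]\Big\rangle , \]
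where $x$ runs through the Chern roots of $\nu_j$. On the other hand, $g$ acts trivially on $H^*(M;\Q)$, so $\Sign(g,M)=\Sign(1,M)$. This is $0$, because by Lemma~\ref{le:descent} the even rational cohomology of $M$ lies in degrees $0$ and $\dim M$. The logarithmic derivative of $(\zeta e^{2x}+1)/(\zeta e^{2x}-1)$ at $x=0$ is $-4/(\zeta-\zeta^{-1})$, so
\[ \sum_j\frac{d_j}{\chi_j(g)-\chi_j(g)^{-1}}=0. \]
Consequently the virtual character
\[ (\chi_1^c-1)\sum_jd_j\prod_{i\neq j}(\chi_i-\chi_i^{-1}) \]
vanishes on the whole of $K$, so it is zero in the group ring of the character group.

This identity involves a bounded number of group elements, so it also holds in the group algebra of $\Gamma$ over the ultrapower of $\Q$. That algebra is a domain, so we can cancel $\chi_1^c-1$. Choose a homomorphism $\Gamma\to\Z$ sending the $\chi_j$ to integers $l_j$ with distinct non-zero absolute values. We obtain an identity of rational functions
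\[ \sum_j\frac{d_j}{T^{l_j}-T^{-l_j}}=0. \]
Expanding at $T=0$ shows that $d_j=0$ for the $j$ with $|l_j|$ least, which is a contradiction.
\end{proof}

\section{Miscellaneous Results}
\label{se:misc}

Two proofs from Section~\ref{se:lim} remain. For the first we need the following facts about a compact manifold $M$. There is a constant $J$, depending only on $M$, with these properties.
\begin{enumerate}
\item Every finite subgroup of $\Diff(M)$ has a nilpotent subgroup of index at most $J$ \cite{CPS}.
\item Every finite subgroup of $\Diff(M)$ can be generated by $J$ elements (\cite{MannSu} and \cite[\S3]{CPS}).
\item Every finite $p$-subgroup of $\Diff(M)$ has a subgroup of index at most $J$ that acts with at most $J$ different stabilisers \cite{CMPS}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{pr:heis}]
If every finite $p$-subgroup, for every $p$, had an abelian subgroup of index at most $I$, then every finite nilpotent subgroup would have one of index at most $I^I$. So by (1) there is a sequence of $p$-groups $P\leq\Diff(M)$ with no abelian subgroup of bounded index. By (3) we can assume that $P$ has a bounded number of stabilisers. Passing to the intersection of their normalisers, we can also assume that they are normal. Both properties are inherited by subgroups, so we only have to find $a$ and $b$.

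If $p$ is large, take a non-central element $a$ of the second centre of $P$ and any $b$ that does not commute with it.

Suppose that $p$ is bounded, and let $A$ be a maximal abelian normal subgroup of $P$. Then $P/A$ is large and acts faithfully on $A$. Its subgroups have a bounded number of generators, by (2), so it has a powerful subgroup of bounded index \cite[2.13]{DDMS}. A powerful group with bounded exponent and a bounded number of generators is bounded, so some $g\in P$ acts on $A$ with large order.

The ring $\End(A)/p^2\End(A)$ is bounded. After replacing $g$ by a bounded power we can therefore assume that $g-1\in p^2\End(A)$. By the binomial theorem, $g^{p^j}-1$ is then $p^j(g-1)$ times a unit, for every $j$. Let $g$ have order $p^m$ on $A$, and put $j=\lceil m/2\rceil$ and $b=g^{p^j}$. The endomorphism $b-1$ has additive order $p^{m-j}$ and lies in $p^j\End(A)$, so $(b-1)^2=0$. Choose $a\in A$ such that $(b-1)a$ has order $p^{m-j}$. Then $[a,b]$ has large order and commutes with $a$ and $b$.
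\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:trivial}]
Write $H^j=H^j(X;\Z_p)$ and let $T$ be the torsion subgroup of $H^*$. The action on $H^*/T$ is defined over $\Z$, so by Minkowski's theorem we can assume that it is trivial. If $T$ is bounded then so is $\Hom(H^*,T)$, and the image of the group in $\Aut(H^*)$ is bounded.

Otherwise $X$ is a rational homology sphere and $T=\langle x\rangle\oplus T'$, with $x$ of large order $t_0$ and $T'$ bounded. The linking form is non-singular, so its value on $(x,x)$ has order $t_0$. An automorphism that preserves the form sends $x$ to $\lambda x+x'$, where $x'\in T'$ and $\lambda^2\equiv1$ modulo $t_0/c$ for a bounded $c$. This leaves a bounded number of possibilities for the image of $x$, and the same is true for $T'$. So in both cases a subgroup of bounded index acts trivially on $H^*$.

This subgroup acts trivially on both ends of the exact sequence
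\[ 0\to H^j/t\to H^j(X;\Z/t)\to\operatorname{Tor}(H^{j+1},\Z/t)\to0. \]
One of the two ends is bounded: if $H^{j+1}$ has large torsion then $0<j<\dim X$, and $H^j$ is contained in $T'$. Hence there is only a bounded number of automorphisms of the middle term that are trivial on both ends.
\end{proof}

\end{document}
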